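\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[a4paper,margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarkb}{Remark on the exceptional set}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Optimal boundary estimates for extremal quasiconformal mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
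We prove a Kellogg--Warschawski theorem for Teichm\"uller's extremal problem in the disc. If the boundary map is a $C^{1+s}$ diffeomorphism, $s\notin\mathbb N$, then the quadratic differential of the extremal extension is $C^s$ up to the boundary for $s<2$, and $C^{1,1}$ for $s>2$. The extremal map is $C^{1+s}$ up to the boundary outside a closed set of length zero. The underlying local $C^{1,1}$ estimate cannot be improved, even when the boundary map is the identity. For merely symmetric boundary maps, the differential belongs to $L^q$ for every finite $q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Basic setting}
This paper concerns the boundary behaviour of solutions to the problem
\begin{equation}\label{problem}
\text{minimize }\ \|\bar\partial f/\partial f\|_{L^\infty(\D)}\ \text{ among quasiconformal } f:\D\to\D \text{ with } f|_\T=h .
\end{equation}
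Here $\D$ is the unit disc and $h$ is a given quasisymmetric homeomorphism of $\T=\partial\D$. A minimizer is called an extremal extension of $h$. We ask how much of the smoothness of $h$ is inherited by the solution.

Let $K>1$, and set
$$k=\frac{K-1}{K+1},\qquad A(\xi+i\eta)=K^{1/2}\xi+iK^{-1/2}\eta .$$

\begin{defin}
A quasiconformal homeomorphism $f$ of $\D$, or of the upper half-plane $\HH$, onto itself is a \emph{Teichm\"uller map} with dilatation $K$ if
$$\bar\partial f=k\,\frac{\overline\varphi}{|\varphi|}\,\partial f\quad\text{a.e.}$$
for some holomorphic function $\varphi\not\equiv0$.
\end{defin}

We recall the standard description of such maps, see \cite{GL}. There is a unique holomorphic function $\psi$ such that, locally away from the zeros of $\varphi$,
\begin{equation}\label{natural}
\Psi\circ f=A\circ\Phi
\end{equation}
for suitable primitives $\Phi$ of $\sqrt\varphi$ and $\Psi$ of $\sqrt\psi$. These primitives are called natural parameters. The map $f$ takes the zeros of $\varphi$ to those of $\psi$, and both functions transform as quadratic differentials. We call $(f,\varphi,\psi)$ a \emph{triple} and write $h$ for the boundary map of $f$. On $\HH$ we always require $f(\infty)=\infty$. If $(f,\varphi,\psi)$ is a triple, then so is its \emph{inverse} $(f^{-1},-\psi,-\varphi)$. Since $\det A=1$,
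\begin{equation}\label{area}
\int_{f(X)}|\psi|=\int_X|\varphi|\qquad\text{for all measurable sets } X.
\end{equation}

A sense-preserving homeomorphism of $\T$ is \emph{symmetric} if its lift $H:\R\to\R$ satisfies
$$\frac{H(x+y)-H(x)}{H(x)-H(x-y)}\to1\quad\text{as } y\to0,\ \text{uniformly in } x.$$
Every sense-preserving $C^1$ diffeomorphism is symmetric.

\subsection{Some previous results}
Problem \eqref{problem} goes back to Teichm\"uller \cite{T}. Extremal extensions always exist, but they need not be unique \cite{S62}. They were characterized by Hamilton, Krushkal, Reich and Strebel, and a Teichm\"uller map with $\varphi\in L^1(\D)$ is the only extremal extension of its boundary values; see \cite{RS,R,GL}. Strebel's frame mapping criterion \cite{S76}, combined with the description of symmetric maps in \cite{GS}, gives the following existence theorem.

\begin{thm}[Strebel]\label{strebel}
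Let $h$ be symmetric and not the restriction of a M\"obius map. Then $h$ has a unique extremal extension, and it is a Teichm\"uller map with $\varphi\in L^1(\D)$.
\end{thm}

The resulting triple is unique up to a common positive factor in $\varphi$ and $\psi$. We call it the \emph{extremal triple} of $h$. Its differential is found by a compactness argument in $L^1$, which leaves the boundary regularity open. To our knowledge, it has not been shown even for $h\in C^\infty$ that $\varphi$ is bounded, or that $f$ is $C^1$ near some boundary point.

Several neighbouring questions are well understood. Smooth diffeomorphisms can be characterized by the existence of extensions whose Beltrami coefficient decays at the boundary, see \cite{M}. Such extensions are never extremal, unless they are conformal. Theorems of Kellogg type hold for quasiconformal maps with smooth Beltrami coefficient \cite{APS} and for minimizers of the Dirichlet energy \cite{KL}. In \eqref{problem}, however, the coefficient is the unknown. It is discontinuous at the zeros of $\varphi$, and these might accumulate on the whole circle. Finally, for linear extremal problems in the Bergman spaces $A^p$, $1<p<\infty$, regularity theorems were proved by Ryabykh \cite{Ry}, Khavinson and Stessin \cite{KS} and Ferguson \cite{F}. The infinitesimal version of \eqref{problem} corresponds to the endpoint $p=1$.

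\subsection{Main results}
Throughout, $s>0$ is not an integer and $C^s=C^{\lfloor s\rfloor,s-\lfloor s\rfloor}$.

\begin{thm}[Regularity on the closed disc]\label{global}
Let $h$ be a sense-preserving $C^{1+s}$ diffeomorphism of $\T$ which is not M\"obius, and let $(f,\varphi,\psi)$ be its extremal triple.
\begin{enumerate}[label=(\roman*)]
\item We have $\varphi,\psi\in C^s(\overline\D)$ if $s<2$, and $\varphi,\psi\in C^{1,1}(\overline\D)$ if $s>2$.
\item The functions $\varphi^\circ(\theta)=\varphi(e^{i\theta})\big(\frac{d}{d\theta}e^{i\theta}\big)^2$ and $\psi^\circ(\theta)=\psi(h(e^{i\theta}))\big(\frac{d}{d\theta}h(e^{i\theta})\big)^2$ satisfy
\begin{equation}\label{bdryeq}
\psi^\circ-\varphi^\circ=k\,\big(|\varphi^\circ|+|\psi^\circ|\big).
\end{equation}
\item The closed set $Z=\{z\in\T:\varphi(z)=0\}$ has length zero, and its complementary arcs $I_j$ satisfy $\sum_j|I_j|\log(1/|I_j|)<\infty$. Near every point of $\T\setminus Z$, the function $\varphi$ is $C^s$ and $f$ is a $C^{1+s}$ diffeomorphism, up to the boundary.
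\end{enumerate}
\end{thm}

Part (i) comes from a local estimate, which we state in the half-plane.

\begin{defin}
For $\Lambda\ge1$, let $\mathcal H_s(\Lambda)$ be the class of increasing homeomorphisms $h$ of $\R$ which are $C^{1+s}$ on $[-2,2]$ and satisfy $h'\ge\Lambda^{-1}$ on $[-2,2]$ and $\|h'\|_{C^s([-2,2])}\le\Lambda$.
\end{defin}

\begin{thm}[Local Schauder estimate]\label{local}
Let $(f,\varphi,\psi)$ be a triple on $\HH$ with $h\in\mathcal H_s(\Lambda)$ and $\varphi\in L^1(B_2^+)$, where $B_r^+=\{z\in\HH:|z|<r\}$. Then, with $C=C(s,K,\Lambda)$,
$$\|\varphi\|_{C^s(B_1^+)}\le C\|\varphi\|_{L^1(B_2^+)}\ \text{ if } s<2,\qquad
\|\varphi\|_{C^{1,1}(B_1^+)}\le C\|\varphi\|_{L^1(B_2^+)}\ \text{ if } s>2 .$$
\end{thm}

No amount of smoothness of $h$ gives an estimate beyond $C^{1,1}$.

\begin{thm}[Sharpness of the $C^{1,1}$ estimate]\label{sharp}
For every $K>1$ there are triples $(f_\eps,\varphi_\eps,\psi_\eps)$ on $\HH$, $0<\eps<1$, with $f_\eps=\id$ on $\R$ and $|\varphi_\eps|\le1$ in $B_2^+$, such that the functions $\varphi_\eps''$ have no common modulus of continuity in $B_1^+$.
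\end{thm}

Our last result covers all boundary maps in Theorem \ref{strebel}. These need not be absolutely continuous.

\begin{thm}[Higher integrability]\label{symm}
Let $h$ be symmetric and not M\"obius. Then its extremal triple satisfies $\sup_\D(1-|z|)^\eps|\varphi(z)|<\infty$ for every $\eps>0$. In particular, $\varphi\in L^q(\D)$ for all $q<\infty$.
\end{thm}

\subsection{The Kellogg--Warschawski theorem and the method of proof}
The classical theorem says that a Riemann map onto a Jordan domain of class $C^{1+s}$ is a $C^{1+s}$ diffeomorphism up to the boundary \cite{P}. Let $\Phi$ be such a map, and let $\Psi$ be a Riemann map onto $A(\Phi(\D))$. Then $f=\Psi^{-1}\circ A\circ\Phi$ is extremal, with $h\in C^{1+s}$ and $\varphi=(\Phi')^2$. This shows that the exponent $s$ in Theorem \ref{global} is optimal for $s<2$. It also shows that we are dealing with a free boundary problem: only $h$ is given, and $\Phi(\D)$ is an unknown flat surface which may have infinitely many cone points.

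As in the methods of Caffarelli and Peral \cite{CP} and Simon \cite{Si}, we compare the problem at small scales with a translation invariant one, namely $h=\id$ on $\R$. The basic quantity is the distance $D$, in the flat metric of $\psi$, between $f$ and an almost holomorphic extension of $h$. It is known that Teichm\"uller maps are harmonic for this metric \cite{GR,Ku}, and that distances between harmonic maps into nonpositively curved spaces are subharmonic \cite{GrS}. Accordingly $D$ is almost subharmonic, and it decays at the boundary. On the other hand, $f$ is nowhere close to a conformal map, so this decay bounds $\varphi$.

The function $D$ also yields a Liouville theorem for the model problem, from which we obtain \eqref{bdryeq}. We then use Dyn'kin's pseudoanalytic reflection \cite{Dy}. Near the zeros of $\varphi$ we separate two ranges of scales, as is done for smooth outer functions in \cite{Sh}.

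\subsection{Some notation}
From now on, triples are on $\HH$ unless stated otherwise, and $z=x+iy$. We set
$$\Pi(a,\delta)=(-a,a)\times(0,\delta),\qquad W_z=\{\zeta:|\zeta-z|<y/2\}.$$
By $U_r(z)$ we denote the disc of radius $r$ about $z$ in the hyperbolic metric $|dz|/y$. We fix $K$, $s$, $\Lambda$ and an irrational number $\sigma\in(0,\min\{s,1\})$. Constants $C$ depend only on these data unless we indicate otherwise. For Theorem \ref{symm} one may take $s=1/2$.

\section{Some tools from real and complex analysis}

We use an extension of Beurling--Ahlfors type. Fix a complex-valued $\chi\in C_c^\infty((-1,1))$ with $\int t^j\chi(t)\,dt=i^j$ for $0\le j\le\lfloor s\rfloor+1$, and put
$$E(z)=E[h](z)=\int h(x+yt)\chi(t)\,dt .$$
If $h$ is a polynomial of degree at most $\lfloor s\rfloor+1$, then $E(z)=h(z)$. For an increasing homeomorphism $h$ of $\R$ and $z\in\HH$, let
\begin{gather*}
S_z(\zeta)=x+y\zeta,\qquad T_z(\zeta)=h(x)+(h(x+y)-h(x))\zeta,\\
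h^z=T_z^{-1}\circ h\circ S_z,\qquad \omega(z)=\sup_{|t|\le2}|h^z(t)-t| .
\end{gather*}

\begin{lem}\label{ext}
\begin{enumerate}[label=(\roman*)]
\item We have $E[h^z]=T_z^{-1}\circ E\circ S_z$ and $\|E[h^z]-\id\|_{C^2(W_i)}\le C\omega(z)$.
\item If $h\in\mathcal H_s(\Lambda)$, then in $\Pi(7/4,1/8)$ we have
$$\omega\le Cy^\sigma,\qquad|\nabla E|\le C,\qquad|\bar\partial E|+y|\nabla\bar\partial E|\le Cy^s .$$
\end{enumerate}
\end{lem}

\begin{proof}
The identity in (i) follows from $\int\chi=1$. For continuous $u$, differentiating the kernel $y^{-1}\chi((\cdot-x)/y)$ gives
$$|\nabla^jE[u](z)|\le Cy^{-j}\sup_{[x-y,x+y]}|u|,\qquad j=0,1,2.$$
For (i), take $u=h^z-\id$. For the bounds on $E$ in (ii), let $u$ be the difference between $h$ and its Taylor polynomial of degree $\lfloor s\rfloor+1$ at $x$, whose extension is holomorphic. The bound on $\omega$ follows from the H\"older continuity and the lower bound of $h'$.
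\end{proof}

For $j\ge1$, divide the strip $2^{-j}\le y\le2^{1-j}$ into closed dyadic squares of side $2^{-j-2}$, and call this family $\mathcal Q_j$. For $Q\in\mathcal Q_j$ put $\ell_Q=2^{-j}$. Note that $Q\subset W_z$ whenever $z\in Q$. Let
$$\mathcal G(z,\zeta)=\frac1{4\pi}\log\Big(1+\frac{4\im z\im\zeta}{|z-\zeta|^2}\Big),\qquad
\gamma(Q,Q')=\frac{\ell_Q\ell_{Q'}}{(\ell_Q+\ell_{Q'}+\dist(Q,Q'))^2}.$$
Thus $\mathcal G$ is the Green function of $\HH$. Comparing the sum with an integral, we get
\begin{equation}\label{rows}
\sum_{Q'\in\mathcal Q_l}\gamma(Q,Q')\le C\min\{1,2^{l-j}\}\qquad\text{for } Q\in\mathcal Q_j .
\end{equation}

\begin{lem}\label{green}
Let $0\le F\in L^2_{loc}(\HH)$ vanish for $y>1$, and let $P=\int_\HH\mathcal G(\cdot,\zeta)F(\zeta)$. Then
$$\sup_QP\le C\sum_{Q'}\gamma(Q,Q')\,\ell_{Q'}\|F\|_{L^2(Q')} .$$
If these sums are finite, then $P$ is continuous and $-\Delta P=F$.
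\end{lem}

\begin{proof}
Let $z\in Q$. If $Q'$ does not touch $Q$, then $\mathcal G(z,\cdot)\le C\gamma(Q,Q')$ on $Q'$. If it does, then $\|\mathcal G(z,\cdot)\|_{L^2(Q')}\le C\ell_{Q'}$ and $\gamma(Q,Q')\ge1/C$. The estimate follows from the Cauchy--Schwarz inequality. Locally, $P$ is the sum of a harmonic function and the logarithmic potential of an $L^2$ function, which gives the last assertion.
\end{proof}

The next lemma is a form of Dyn'kin's criterion \cite{Dy}.

\begin{lem}\label{reflect}
Let $u\in C^1(B_1^+)$ satisfy $|\bar\partial u|\le y^{s-1}$, $|\im u|\le1$ and $\im u\to0$ as $y\to0$. Then $u$ extends continuously to $(-1,1)$, and
$$\|u-u(0)\|_{C^s([-1/2,1/2])}\le C,\qquad|u(z)-u(0)|\le C|z|^\sigma\ \text{ in } B_{1/2}^+ .$$
\end{lem}

\begin{proof}
Extend $b=\bar\partial u$ to $\D$ by $b(\bar z)=\overline{b(z)}$, and by zero outside $\D$. Let $b_j$ be its part in $2^{-j}\le|y|<2^{1-j}$, and put $v_j=b_j*\frac1{\pi z}$. If $|z-z'|=d$, then the integral of $d\,|z-\zeta|^{-1}|z'-\zeta|^{-1}$ over $1\le|\im\zeta|\le2$ is at most $Cd\log(2/d)$ for $d\le1$, and at most $C\log(2d)$ for $d\ge1$. Scaling gives the first of the bounds
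$$|v_j(z)-v_j(z')|\le C2^{-js}(2^j|z-z'|)^\sigma,\qquad|v_j^{(n)}(x)|\le C_n2^{j(n-s)}\quad(x\in\R,\ n\ge1),$$
and the second follows by differentiating the kernel. Moreover $\sum_j|v_j(2i)|\le C$. Hence $v=\sum_jv_j$ is bounded in $C^\sigma(\overline\D)$. Splitting the series for the increments of $v^{(\lfloor s\rfloor)}$ at $2^j|x-x'|=1$ shows that $\|v\|_{C^s([-1,1])}\le C$.

Now $\bar\partial v=b$, and $v$ is real on $\R$. So $u-v$ is holomorphic in $B_1^+$, and its imaginary part is bounded and vanishes on $(-1,1)$. The Schwarz reflection principle and interior estimates finish the proof.
\end{proof}

We also use two classical facts about holomorphic functions $\phi$ with $|\phi|\le1$ in $B_1^+$. Let $0<r<1$.
\begin{itemize}
\item (Privalov--Kellogg) If $\phi$ is continuous up to $(-1,1)$ and $\|\phi\|_{C^s((-1,1))}\le1$, then $\|\phi\|_{C^s(B_r^+)}\le C(s,r)$.
\item (Hardy--Littlewood) If $s<2$ and $|\phi''|\le y^{s-2}$, then $\|\phi\|_{C^s(B_r^+)}\le C(s,r)$.
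\end{itemize}

\section{The flat metric and the displacement function}

Let $\mathcal F$ be the family of $K$-quasiconformal homeomorphisms of $\HH$ fixing $0$, $1$ and $\infty$. It is closed under inversion, and it is compact for locally uniform convergence in $\HH\cup\R$, see \cite{LV}.

\begin{lem}\label{compact}
Let $(f_n,\varphi_n,\psi_n)$ be triples with $f_n\in\mathcal F$, and let the $\varphi_n$ be locally uniformly bounded in a domain $U\subset\HH$. Along a subsequence, $f_n\to f\in\mathcal F$, $\varphi_n\to\varphi$ in $U$ and $\psi_n\to\psi$ in $f(U)$, locally uniformly. Either $\varphi\equiv0$ and $\psi\equiv0$, or neither vanishes identically and $f$ has Beltrami coefficient $k\overline\varphi/|\varphi|$ in $U$. In the second case, if $U=\HH$, then $(f,\varphi,\psi)$ is a triple.
\end{lem}

\begin{proof}
We may assume that $f_n\to f$ and $f_n^{-1}\to f^{-1}$. By \eqref{area}, the $\psi_n$ are bounded in $L^1_{loc}(f(U))$, so Montel's theorem applies to both sequences. Also by \eqref{area}, $\varphi\equiv0$ if and only if $\psi\equiv0$. Otherwise, \eqref{natural} passes to the limit near each point $z$ with $\varphi(z)\psi(f(z))\ne0$, and the remaining points are isolated.
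\end{proof}

For a holomorphic function $\psi\not\equiv0$ on $\HH$, let $d_\psi(p,q)$ be the infimum of $\int|\psi|^{1/2}|dw|$ over all piecewise smooth curves from $p$ to $q$ in $\HH$. This metric is in general incomplete, so we prove the convexity property that we need.

\begin{lem}\label{flat}
\begin{enumerate}[label=(\roman*)]
\item Let $\Psi_1,\Psi_2$ be natural parameters near two points where $\psi\ne0$. Then $d_\psi(\Psi_1^{-1}(\zeta_1),\Psi_2^{-1}(\zeta_2))$ is locally a convex function of $(\zeta_1,\zeta_2)$, and it is locally $1$-Lipschitz in each variable.
\item Let $\psi_n\to\psi$ locally uniformly, and let $p_n\to p$ and $q_n\to q$ in $\HH$. Then $\limsup d_{\psi_n}(p_n,q_n)\le d_\psi(p,q)$. If $\psi$ is a nonzero constant, then $d_{\psi_n}(p_n,q_n)\to|\psi|^{1/2}|p-q|$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The metrics $(|\psi|^2+\eps y^{-4})^{1/4}|dz|$ are smooth and complete. Their curvature is nonpositive, because a sum of log-subharmonic functions is log-subharmonic. Hence their distance functions are convex along pairs of geodesics. As $\eps\downarrow0$, these distances decrease to $d_\psi$, locally uniformly. In a natural parameter the metrics converge smoothly to the Euclidean metric, so geodesics with given initial data converge to straight lines. This proves convexity. The Lipschitz bound is the triangle inequality.

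(ii) The first claim follows by testing with a fixed curve. Let $\psi$ be constant and $p\ne q$. Near the segment $[p,q]$ there are natural parameters $\Psi_n$ converging to $\sqrt\psi\,w$. Thus for large $n$ there is an arc $c_n$ from $p_n$ to $q_n$, free of zeros, such that $\Psi_n\circ c_n$ is a straight segment of unit speed. The function $t\mapsto d_{\psi_n}(p_n,c_n(t))$ is convex by (i). It is at most $t$, and it equals $t$ for small $t$. Therefore it equals $t$ throughout, and $d_{\psi_n}(p_n,q_n)=|\Psi_n(p_n)-\Psi_n(q_n)|$.
\end{proof}

\begin{defin}
Given a triple, let $E=E[h]$. Wherever $E$ takes values in $\HH$, we define the \emph{displacement function} $D$ and the error term $F$ by
$$D=d_\psi(f,E),\qquad F=2\,\frac{|\psi'(E)|}{|\psi(E)|^{1/2}}\,|\partial E|\,|\bar\partial E|+|\psi(E)|^{1/2}|\Delta E| .$$
\end{defin}

Fix a closed hyperbolic disc $V$ about $i$ which contains $\{|\zeta-i|\le3/4\}$ and all sets $f(W_i)$ with $f\in\mathcal F$. Let $V'$ be a larger concentric disc, and fix $L\ge1$ such that $f^{-1}(V')\subset U_L(i)$ for all $f\in\mathcal F$. We measure the size of $\varphi$ by
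$$N(z)=\Big(\int_{U_L(z)}|\varphi|\Big)^{1/2}.$$
The mean value inequality gives $y^2|\varphi(z)|\le CN(z)^2$. If $f\in\mathcal F$, then $\int_{V'}|\psi|\le N(i)^2$ by \eqref{area}. Cauchy's estimates and the identity $\Delta|\psi|=|\psi'|^2/|\psi|$, tested with a cutoff function, then give
\begin{equation}\label{psibound}
\sup_V\big(|\psi|+|\psi'|\big)+\int_V\frac{|\psi'|^2}{|\psi|}\le CN(i)^2 .
\end{equation}

The \emph{normalization at $z$} of a triple is the triple
$$\big(T_z^{-1}\circ f\circ S_z,\ \ y^2\varphi\circ S_z,\ \ (T_z')^2\,\psi\circ T_z\big).$$
Its map lies in $\mathcal F$ and has boundary values $h^z$. Normalization replaces $N$, $D$, $\omega$ and $F$ by $N\circ S_z$, $D\circ S_z$, $\omega\circ S_z$ and $y^2F\circ S_z$.

\begin{lem}\label{displ}
There is $\omega_0>0$ with the following property. If $\omega(z)\le\omega_0$, then $D$ is defined and continuous in $W_z$, it satisfies $\Delta D\ge-F$ there in the sense of distributions, and
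$$\sup_{W_z}D\le CN(z),\qquad y\|F\|_{L^2(W_z)}\le C\omega(z)N(z).$$
\end{lem}

\begin{proof}
After normalization, $z=i$ and $f\in\mathcal F$. For small $\omega_0$, Lemma \ref{ext}(i) shows that $E$ is a local diffeomorphism of $W_i$ into $V$, with $|\partial E|\le2$ and $|\bar\partial E|+|\Delta E|\le C\omega(i)$. The two bounds now follow from \eqref{psibound}.

Outside a discrete subset of $W_i$, both $\psi\circ f$ and $\psi\circ E$ are nonzero. There $D$ is locally the convex function of Lemma \ref{flat}(i), evaluated at $(\Psi_1\circ f,\Psi_2\circ E)$. The first argument is harmonic by \eqref{natural}. The second satisfies
$$|\Delta(\Psi_2\circ E)|=|4\Psi_2''(E)\,\partial E\,\bar\partial E+\Psi_2'(E)\Delta E|\le F .$$
Mollifying the convex function and using the chain rule, we obtain $\Delta D\ge-F$ outside the discrete set. This set is removable, since $D$ and the logarithmic potential of $F1_{W_i}$ are continuous.
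\end{proof}

\section{A Liouville theorem for the model problem}

For $\zeta=\xi+i\eta$, a direct computation gives
\begin{equation}\label{algebra}
(A\zeta)^2-\zeta^2=(K-1)\xi^2+(1-K^{-1})\eta^2=k\big(|\zeta|^2+|A\zeta|^2\big).
\end{equation}
Moreover, $A\zeta=\frac{\kappa}{2k}\zeta+\frac\kappa2\bar\zeta$ with $\kappa=K^{1/2}-K^{-1/2}$.

\begin{thm}\label{liouville}
Let $(f,\varphi,\psi)$ be a triple with $h=\id$ and $\varphi$ bounded. Then $\varphi$ and $\psi$ are constant, and $\psi-\varphi=k(|\varphi|+|\psi|)$.
\end{thm}

\begin{proof}
Here $E=\id$, $\omega=0$, $F=0$ and $N\le Cy$. By \eqref{psibound}, applied to the normalization at each point, $\psi$ is bounded. By Lemma \ref{displ} for the triple and its inverse, the functions
$$D(z)=d_\psi(f(z),z),\qquad D^*(z)=d_\varphi(f^{-1}(z),z)$$
are subharmonic and at most $Cy$.

\emph{Step 1: boundary values.} At almost every $x\in\R$, both differentials have nonzero nontangential limits $\varphi(x)$ and $\psi(x)$. Consider the triples
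\begin{equation}\label{zoom}
\Big(\frac{f(x+r\,\cdot)-x}r,\ \varphi(x+r\,\cdot),\ \psi(x+r\,\cdot)\Big).
\end{equation}
By Lemma \ref{compact}, they subconverge as $r\to0$ to a triple with constant differentials $\varphi(x)$, $\psi(x)$, whose map $f_0$ is the identity on $\R$. Write $\varphi(x)=\zeta^2$. Then \eqref{natural} forces $\psi(x)=(A\zeta)^2$ and $f_0(z)=A(\zeta z)/A\zeta$. Hence $|A\zeta|\,|f_0(i)-i|=\kappa|\zeta|$. By \eqref{algebra} and Lemma \ref{flat}(ii), for almost every $x$ we have
\begin{gather}
\psi(x)-\varphi(x)=k\big(|\varphi(x)|+|\psi(x)|\big),\label{ae1}\\
\lim_{y\to0}\frac{D(x+iy)}{\kappa y}=|\varphi(x)|^{1/2},\qquad\lim_{y\to0}\frac{D^*(x+iy)}{\kappa y}=|\psi(x)|^{1/2}.\label{ae2}
\end{gather}
The second limit is the first one for the inverse triple. The bounded holomorphic function $\psi-\varphi$ has positive boundary values, so it is a constant $c>0$.

\emph{Step 2: behaviour at infinity.} Let
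$$\alpha=\sup_\HH\frac D{\kappa y},\qquad\beta=\sup_\HH\frac{D^*}{\kappa y}.$$
The function $v=\kappa\alpha y-D$ is nonnegative and superharmonic. We claim that $v_r=v(r\,\cdot)/r$ tends to zero pointwise as $r\to\infty$. The $v_r$ are locally equicontinuous, since $\psi$ is bounded and $f(r\,\cdot)/r\in\mathcal F$. If the claim fails at $z_0$, then along a sequence $r_n\to\infty$ the $v_{r_n}$ have a common positive lower bound on a fixed disc about $z_0$. The minimum principle gives $v_{r_n}\ge c_1\mathcal G(\cdot,z_0)$ outside this disc, with $c_1>0$. Thus for every $z\in\HH$,
$$v(z)\ge c_1\lim_{n\to\infty}r_n\,\mathcal G(z/r_n,z_0)=\frac{c_1\im z_0}{\pi|z_0|^2}\,y .$$
This contradicts the definition of $\alpha$. So $D(rz)/r\to\kappa\alpha y$, and likewise $D^*(rz)/r\to\kappa\beta y$.

\emph{Step 3: conclusion.} Take $x=0$ in \eqref{zoom} and let $r\to\infty$ along a subsequence. The limit satisfies $\psi_\infty-\varphi_\infty=c>0$, so it is a triple satisfying the hypotheses of the theorem. By Step 2 and Lemma \ref{flat}(ii), its displacement functions satisfy $D_\infty\ge\kappa\alpha y$ and $D^*_\infty\ge\kappa\beta y$. Applying \eqref{ae1} and \eqref{ae2} to this triple gives
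$$c/k\ge\alpha^2+\beta^2 .$$
For the original triple, the same formulas give, almost everywhere on $\R$,
$$|\varphi|\le\alpha^2,\qquad|\psi|\le\beta^2,\qquad|\varphi|+|\psi|=c/k .$$
Therefore $|\varphi|=\alpha^2$ and $|\varphi+c|=\beta^2$ almost everywhere on $\R$. It follows that $\re\varphi$ has constant boundary values, so $\varphi$ is constant. Then $\psi$ is constant too, and \eqref{ae1} is the stated identity.
\end{proof}

\section{Higher integrability and boundedness of $\varphi$}

\subsection{An approximation argument}
Lemma \ref{displ} bounds $D$ by $N$. The next lemma is an approximate converse.

\begin{lem}\label{approx}
For every $\eps>0$ there are $\omega_\eps\in(0,\omega_0]$ and $C_\eps\ge1$ such that, for every triple and every $z$ with $\omega(z)\le\omega_\eps$,
$$N(z)\le\eps\sup_{U_{2L}(z)}N+C_\eps\sup_{W_z}D .$$
\end{lem}

\begin{proof}
Suppose not. After normalizing and multiplying the differentials by constants, we find triples with $f_n\in\mathcal F$ and
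$$N_n(i)=1,\qquad\sup_{U_{2L}(i)}N_n\le1/\eps,\qquad\omega_n(i)\to0,\qquad\sup_{W_i}D_n\to0 .$$
Apply Lemma \ref{compact} with $U=U_{2L}(i)$. The limit satisfies $\int_{U_L(i)}|\varphi|=1$. Hence $\psi\not\equiv0$, and the Beltrami coefficient of $f$ has modulus $k$ in $U$.

Let $\zeta\in W_i$, and suppose that $f(\zeta)\ne\zeta$. Choose a closed annulus in $f(U)$, centred at $f(\zeta)$, which contains no zero of $\psi$ and separates $f(\zeta)$ from $\zeta$. We have $E_n(\zeta)\to\zeta$ by Lemma \ref{ext}(i). So for large $n$ every curve from $f_n(\zeta)$ to $E_n(\zeta)$ crosses the annulus, and $\liminf D_n(\zeta)>0$. This is impossible. Thus $f=\id$ in $W_i$, which contradicts $k>0$.
\end{proof}

\subsection{Two iteration arguments}

\begin{prop}\label{bounded}
If $h\in\mathcal H_s(\Lambda)$ and $\varphi\in L^1(B_2^+)$, then $\sup_{B_{3/2}^+}|\varphi|\le C\|\varphi\|_{L^1(B_2^+)}$.
\end{prop}

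\begin{proof}
Assume that $\|\varphi\|_{L^1(B_2^+)}=1$. Choose $\delta_0\le1/8$ so that $U_L(z)\subset B_2^+$ and $\omega(z)\le\omega_0$ for all $z\in\Pi(7/4,\delta_0)$. In this rectangle $N\le1$, and $N\to0$ as $y\to0$.

Let $3/2<a'<a\le7/4$ and $\delta\le\delta_0$. Let $0\le\beta<1$ with $\beta+\sigma\ne1$, and put $\beta'=\min\{\beta+\sigma,1\}$. We show that
\begin{equation}\label{step}
N\le C_0y^\beta\ \text{ in }\Pi(a,\delta)\quad\Longrightarrow\quad N\le Cy^{\beta'}\ \text{ in }\Pi(a',\delta').
\end{equation}
Here $C$ and $\delta'$ may also depend on $C_0,\beta,a,a',\delta$.

Let $P$ be the Green potential of $F1_{\Pi(a,\delta)}$. By Lemmas \ref{ext}(ii) and \ref{displ}, we have $\ell_Q\|F\|_{L^2(Q\cap\Pi(a,\delta))}\le C\ell_Q^{\beta+\sigma}$. Lemma \ref{green} and \eqref{rows} give, for $Q\in\mathcal Q_j$,
$$\sup_QP\le C\sum_{l\ge1}\min\{1,2^{l-j}\}\,2^{-l(\beta+\sigma)}\le C2^{-j\beta'} .$$
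The function $D-P$ is subharmonic and at most $C$ in $\Pi(a,\delta)$, and its upper limit on the bottom side is at most $0$. Comparison with the harmonic measure of the other three sides gives $D-P\le Cy$ in $\Pi(a'',\delta)$, where $a''=(a+a')/2$. Hence $D\le Cy^{\beta'}$ there.

Take $\eps=e^{-4L}$. Choose $\delta'\le\frac14\min\{\delta,a''-a'\}$ so that $\omega\le\omega_\eps$ in $\Pi(a,2\delta')$. Given $z\in\Pi(a',\delta')$, let $n\ge0$ be the largest integer with $e^{2Ln}y\le\delta'$. Let $m_j$ be the maximum of $N$ on the closed hyperbolic disc of radius $2Lj$ about $z$. Points $\zeta$ of this disc satisfy $\im\zeta\le e^{2Lj}y$ and $|\re\zeta-x|\le e^{2Lj}y$. So $m_n\le1$, and Lemma \ref{approx} gives
$$m_j\le\eps m_{j+1}+C(e^{2Lj}y)^{\beta'}\qquad(0\le j<n).$$
Therefore $N(z)=m_0\le e^{-4Ln}+Cy^{\beta'}\le Cy^2+Cy^{\beta'}$. This proves \eqref{step}.

Starting from $\beta=0$, finitely many applications of \eqref{step} give $N\le Cy$ in some $\Pi(3/2,\delta)$. The case $\beta+\sigma=1$ never occurs because $\sigma$ is irrational. Thus $|\varphi|\le C$ in this rectangle. In the rest of $B_{3/2}^+$ we use the mean value inequality.
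\end{proof}

If $\omega$ tends to zero without a rate, we absorb the error term instead.

\begin{prop}\label{periodic}
Let $(f,\varphi,\psi)$ be a triple with $f(z+1)=f(z)+1$ and $1$-periodic differentials. Assume that $\varphi$ is integrable over $\{0<x<1\}$, and that $\omega\to0$ uniformly as $y\to0$. Then $\sup_{0<y<1}y^{-\beta}N<\infty$ for every $\beta\in(0,1)$.
\end{prop}

\begin{proof}
Fix $p\in[2,\infty)$ with $1-1/p>\beta$; constants may depend on $p$ and $\beta$. For a $1$-periodic function $u$, let $[u]_j$ be the $\ell^p$ norm of the numbers $\sup_Q|u|$, where $Q$ runs over the squares of $\mathcal Q_j$ in one period. The sequence $M_j=[N]_j$ is bounded, because the hyperbolic $L$-neighbourhoods of the squares have bounded overlap and $p\ge2$.

Given $\eps>0$, choose $\delta<1$ so that $\omega\le\min\{\omega_\eps,\eps/C_\eps\}$ for $y\le\delta$. Let $P$ be the Green potential of $F1_{\{y<\delta\}}$. Consider the periodized matrix $\gamma(Q,Q')$ with $Q\in\mathcal Q_j$ and $Q'\in\mathcal Q_l$. By \eqref{rows}, its row sums are at most $C\min\{1,2^{l-j}\}$ and its column sums are at most $C\min\{1,2^{j-l}\}$. Schur's test and Lemmas \ref{green} and \ref{displ} give
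$$[P]_j\le\frac{C\eps}{C_\eps}\sum_{l\ge1}\theta_{j-l}M_l,\qquad
\theta_n=\begin{cases}2^{-n(1-1/p)},&n\ge0,\\2^{n/p},&n<0.\end{cases}$$
In $0<y<\delta$, the function $D-P$ is periodic, subharmonic and bounded above, and $D\le CN\to0$ as $y\to0$. Hence $D\le P+C_1y$ there, for some $C_1<\infty$.

By Lemma \ref{approx} there is $n_0=n_0(L)$ such that, for all large $j$,
$$M_j\le C\sum_{|l-j|\le n_0}\big(\eps M_l+C_\eps[D]_l\big).$$
Since $[y]_j\le C2^{-j(1-1/p)}$, we obtain
$$M_j\le C\eps\sum_{l\ge1}\theta_{j-l}M_l+C_22^{-j(1-1/p)}\qquad\text{for all } j\ge1 .$$
Here $C_2$ depends on $\eps$ and the triple, but $C$ does not. For $\tau>1$, let $w_j=\min\{2^{\beta j},\tau\}$. Then $w_j/w_l\le\max\{1,2^{\beta(j-l)}\}$, and $\sum_n\theta_n\max\{1,2^{\beta n}\}<\infty$. So the finite number $X=\sup_jw_jM_j$ satisfies $X\le C\eps X+C_2$. We fix $\eps$ with $C\eps\le1/2$ and let $\tau\to\infty$. This gives $M_j\le2C_22^{-\beta j}$.
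\end{proof}

\section{The boundary equation}

We call a triple \emph{admissible} if $h\in\mathcal H_s(\Lambda)$ and $|\varphi|\le1$ in $B_2^+$. Fix $r_0\le1/8$ such that, for all admissible triples, $\omega(z)\le\omega_0$ and $U_L(z)\subset B_2^+$ whenever $z\in B_{r_0}^+$. In $B_{r_0}^+$ we define
$$\tilde\psi=(\psi\circ E)\,(\partial_xE)^2,\qquad G=\tilde\psi-\varphi .$$
There $N\le Cy$, and $T_z'$ is comparable to $y$. So \eqref{psibound}, applied to the normalization at $z$, gives $|\psi(E)|+y|\psi'(E)|\le C$. By Lemma \ref{ext}(ii),
\begin{equation}\label{dbarG}
|G|\le C,\qquad|\bar\partial G|\le Cy^{s-1}\qquad\text{in } B_{r_0}^+ .
\end{equation}

\begin{lem}\label{asym}
For every $\eta>0$ there is $\delta>0$ such that every admissible triple satisfies
$$\big|G-k(|\varphi|+|\tilde\psi|)\big|\le\eta\qquad\text{in } B_{r_0}^+\cap\{y<\delta\}.$$
\end{lem}

\begin{proof}
Suppose that the inequality fails for a sequence of admissible triples, at points $z_n$ with $y_n\to0$. Normalize the $n$-th triple at $z_n$, and divide its differentials by $y_n^2$. The new boundary maps tend to the identity locally uniformly on $\R$. The new first differentials $\varphi_n\circ S_{z_n}$ are bounded by $1$ on sets which exhaust $\HH$.

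By Lemma \ref{compact}, a subsequence has a limit $(f,\varphi,\psi)$. Either $\varphi\equiv\psi\equiv0$, or Theorem \ref{liouville} applies. In both cases $\psi(i)-\varphi(i)=k(|\varphi(i)|+|\psi(i)|)$. On the other hand $\varphi_n(z_n)\to\varphi(i)$, and $\tilde\psi_n(z_n)\to\psi(i)$ by Lemma \ref{ext}(i). This is a contradiction.
\end{proof}

In particular $\im G\to0$ as $y\to0$. By \eqref{dbarG}, Lemma \ref{reflect} applies after scaling and gives the following.

\begin{cor}\label{gsmooth}
For an admissible triple, $G$ extends continuously to $(-r_0,r_0)$. Its boundary function $g$ is nonnegative, and $k(|\varphi|+|\tilde\psi|)(z)\to g(x_0)$ as $z\to x_0\in(-r_0,r_0)$. Moreover,
$$\|g\|_{C^s([-r_0/2,r_0/2])}\le C,\qquad|G(z)-g(0)|\le C|z|^\sigma\ \text{ in } B_{r_0/2}^+ .$$
\end{cor}

Where $g>0$, the quotient $\varphi/G$ therefore approaches the ellipse
$$\mathcal E=\{w\in\CC:|w|+|w+1|=1/k\}.$$
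It matters here that Lemma \ref{asym} holds at all points near the boundary. An identity for nontangential limits alone would not exclude infinitely many zeros of $\varphi$ nearby.

\begin{lem}\label{nondeg}
For every $\lambda>0$ there are $r_\lambda\in(0,1)$ and $C_\lambda$ such that every admissible triple with $g(0)\ge\lambda$ satisfies $\|\varphi\|_{C^s(B_{r_\lambda}^+)}\le C_\lambda$.
\end{lem}

\begin{proof}
By Corollary \ref{gsmooth} and Lemma \ref{asym}, there is $r=r(\lambda)\le r_0/2$ such that in $B_r^+$ we have $|G|\ge\lambda/2$, and $R=\varphi/G$ satisfies
$$\big||R|+|R+1|-1/k\big|\le\tfrac12(1/k-1).$$
The left-hand side tends to zero as $y\to0$. In particular, $R$ takes values in a fixed compact subset of $\CC\setminus[-1,0]$.

Let $J:\CC\setminus[-1,0]\to\CC\setminus\overline\D$ be the conformal map with inverse $w=(J-1)^2/(4J)$. Then $|w|+|w+1|=\frac12(|J|+|J|^{-1})$, so $|J|$ equals a constant $\varrho>1$ on $\mathcal E$. Since $B_r^+$ is simply connected, we can define
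$$u=i\log\big(J(R)/\varrho\big).$$
The imaginary part of $u$ is bounded and tends to zero as $y\to0$. As $\varphi$ is holomorphic, \eqref{dbarG} gives $|\bar\partial u|\le C_\lambda y^{s-1}$. By Lemma \ref{reflect}, $J(R)=\varrho e^{-iu}$ is continuous up to $(-r,r)$ and bounded in $C^s([-r/2,r/2])$. The same then holds for $R$, and for $\varphi=GR$. The Privalov--Kellogg theorem gives the claim with $r_\lambda=r/4$.
\end{proof}

\section{Proofs of the main results}

Let $h\in\mathcal H_s(\Lambda)$, $[x_0-2r,x_0+2r]\subset[-2,2]$ and $c>0$. The rescaled triple
\begin{equation}\label{rescale}
\Big(\frac{f(x_0+r\,\cdot)-h(x_0)}r,\ \ c\,\varphi(x_0+r\,\cdot),\ \ c\,\psi(h(x_0)+r\,\cdot)\Big)
\end{equation}
again has its boundary map in $\mathcal H_s(\Lambda)$, and its function $G$ is $c\,G(x_0+r\,\cdot)$.

\begin{proof}[Proof of Theorem \ref{local}]
Put $t=\min\{s,2\}$. We show that every admissible triple satisfies
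\begin{equation}\label{goal}
|\varphi''(iy)|\le Cy^{t-2}\qquad(0<y<1).
\end{equation}
This suffices. Indeed, Proposition \ref{bounded}, the rescaling \eqref{rescale} with $|x_0|\le5/4$ and $r=1/8$, and interior estimates then give
$$|\varphi|+y^{2-t}|\varphi''|\le C\|\varphi\|_{L^1(B_2^+)}\qquad\text{in } B_{5/4}^+ .$$
For $s>2$ this is the theorem. For $s<2$ the theorem follows by the Hardy--Littlewood criterion.

Let $\rho=c_0\,g(0)^{1/t}$, where the constant $c_0>0$ is so small that $\rho\le r_0/2$ for all admissible triples. We claim that
$$g(x)\le C(\rho+|x|)^t\qquad\text{for }|x|\le r_0/2 .$$
For $s<1$ this is immediate from Corollary \ref{gsmooth}. For $s>1$ we use Glaeser's argument. We have $|g(x)-g(0)-g'(0)x|\le C|x|^t$. If $\rho>0$, then $g(\pm\rho)\ge0$ gives $|g'(0)|\le C\rho^{t-1}$. If $\rho=0$, then $g$ has a minimum at $0$, so $g'(0)=0$. The claim follows in both cases.

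Let $\rho'>\rho$. By Corollary \ref{gsmooth}, the modulus of the holomorphic function $\varphi(z)(z+i\rho')^{-t}$ has upper limit at most $C$ at every boundary point of $B_{r_0/2}^+$. We apply the maximum principle and let $\rho'\downarrow\rho$. Since also $|\varphi|\le1$, we get
\begin{equation}\label{growth}
|\varphi(z)|\le C_1(\rho+|z|)^t\qquad\text{in } B_2^+ .
\end{equation}
If $\rho=0$, then \eqref{goal} follows from Cauchy's estimate in $W_{iy}$.

If $\rho>0$, apply \eqref{rescale} with $x_0=0$, $r=\rho$ and $c^{-1}=C_1(3\rho)^t$. By \eqref{growth}, the new triple $(\hat f,\hat\varphi,\hat\psi)$ is admissible, and
$$\hat g(0)=\lambda:=C_1^{-1}(3c_0)^{-t}.$$
This number does not depend on the triple. Lemma \ref{nondeg} and Cauchy's estimate give $|\hat\varphi''(iy)|\le Cy^{t-2}$ for $y<r_\lambda/2$. Scaling back, we obtain \eqref{goal} for $y<r_\lambda\rho/2$. For larger $y$, \eqref{growth} gives $|\varphi|\le Cy^t$ in $W_{iy}$, and \eqref{goal} follows from Cauchy's estimate.
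\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Fix $z_0\in\T$. Choose M\"obius maps $M_1,M_2:\HH\to\D$ with $M_1(0)=z_0$ and $M_2(\infty)=h(M_1(\infty))$. They transform the extremal triple into a triple on $\HH$ with integrable differentials and with boundary map in $\mathcal H_s(\Lambda)$, for some $\Lambda$. Theorem \ref{local} gives (i) for $\varphi$ near $z_0$. The inverse triple gives (i) for $\psi$.

By Proposition \ref{bounded}, we can make the transformed triple admissible by a rescaling \eqref{rescale} with $x_0=0$. As $z\to0$, we have $\tilde\psi(z)\to\psi(h(0))h'(0)^2$. So Lemma \ref{asym} gives \eqref{bdryeq} at $z_0$, with $x$ as the boundary parameter. A change of parameter multiplies $\varphi^\circ$ and $\psi^\circ$ by the same positive number. This proves (ii).

Since $\varphi$ is bounded and $\varphi\not\equiv0$, we have $\log|\varphi|\in L^1(\T)$. If $Z\ne\emptyset$, then $|\varphi|$ is bounded by a multiple of $\dist(\cdot,Z)^\sigma$, so $\log\dist(\cdot,Z)\in L^1(\T)$. This is the Beurling--Carleson condition, and it is equivalent to the assertions about $Z$ in (iii).

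Finally, let $z_0\notin Z$. In the half-plane picture $\varphi(0)\ne0$, so $g(0)>0$. Also $\psi(h(0))\ne0$, by \eqref{bdryeq} and $k<1$. Lemma \ref{nondeg}, applied to the triple and to its inverse, shows that $\varphi$ and $\psi$ are $C^s$ up to the boundary near $0$ and $h(0)$ respectively. Their natural parameters are therefore $C^{1+s}$ with nonzero derivative. Hence $f=\Psi^{-1}\circ A\circ\Phi$ is a $C^{1+s}$ diffeomorphism up to the boundary near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We construct a triple with $h=\id$ and $|\varphi|\le C|z+i|^2$ for which $\varphi''$ is not constant. The theorem then follows by taking
$$f_\eps=\eps f(\cdot/\eps),\qquad\varphi_\eps=c\,\eps^2\varphi(\cdot/\eps),\qquad\psi_\eps=c\,\eps^2\psi(\cdot/\eps)$$
with a small fixed $c>0$, because $\varphi_\eps''(\eps z)=c\,\varphi''(z)$.

\emph{Step 1: a family of candidates.} The ellipse $\mathcal E$ meets $\R$ at $v=1/(K-1)$ and at $-1-v$. For $p\in\mathcal E$ with $\im p<0$, let $\Gamma_p$ be the closed arc of $\mathcal E$ from $p$ to $\bar p$ through $v$. Let $R$ be the conformal map of $\HH$ onto $\widehat\CC\setminus\Gamma_p$ with $R(i)=\infty$ and $\lim_{y\to1}(1-y)R(iy)>0$. It extends continuously to $\R\cup\{\infty\}$, and $R(-\bar z)=\overline{R(z)}$ by uniqueness. Hence $R(iy)$ increases from $v$ to $+\infty$ on $(0,1)$, and from $-\infty$ to $v$ on $(1,\infty)$. In particular $R(0)=R(\infty)=v$. Put
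$$\varphi=(z^2+1)R,\qquad\psi=(z^2+1)(R+1).$$
These functions are holomorphic in $\HH$. Each has exactly one zero, at $iy_0$ and $iy_1$ respectively, where $1<y_1<y_0$. On the imaginary axis, each is positive below its zero and negative above it. The maximum principle for $(R-v)(z-i)/(z+i)$ gives
\begin{equation}\label{model}
|\varphi(z)-v(z^2+1)|\le\diam(\Gamma_p)\,|z+i|^2 .
\end{equation}
If $\varphi''$ were constant, then $R(0)=R(\infty)=v$ would give $R=v+c_1z/(z^2+1)$ for some $c_1\in\CC$, and $\Gamma_p$ would lie on a line. So $\varphi''$ is not constant.

\emph{Step 2: the choice of $p$.} Let
$$I_0=\int_0^{y_0}\sqrt{\varphi(iy)}\,dy,\qquad I_1=\int_0^{y_1}\sqrt{\psi(iy)}\,dy .$$
By Carath\'eodory's kernel theorem \cite{P} and \eqref{model}, these numbers depend continuously on $p$. As $p\to v$, \eqref{model} shows that $y_0,y_1\to1$ and
$$I_1/I_0\to\sqrt{(v+1)/v}=K^{1/2}.$$

Now let $p\to-1-v$. The kernel of the domains $\widehat\CC\setminus\Gamma_p$ with respect to $0$ is the interior of $\mathcal E$. The maps $R(y_0\,\cdot)$ vanish at $i$ and increase along the imaginary axis there. So they converge locally uniformly to a conformal map $R_0$ of $\HH$ onto the interior of $\mathcal E$. Their poles $i/y_0$ must leave every compact subset of $\HH$, so $y_0\to\infty$. For $0<y<1$, the function $u(y)=-R_0(iy)$ satisfies $0<u<1+v$, and hence $(u-1)_+<u/K$. By \eqref{model} and dominated convergence,
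$$\frac{I_1}{I_0}\to\frac{\int_0^1y\,(u-1)_+^{1/2}\,dy}{\int_0^1y\,u^{1/2}\,dy}<K^{-1/2}.$$
We can therefore fix $p$ such that $I_1=K^{-1/2}I_0$.

\emph{Step 3: the map.} In the quadrant $\Omega=\{x>0,\ y>0\}$, let $\Phi=\int_0^z\sqrt\varphi$ and $\Psi=\int_0^z\sqrt\psi$, where the roots are positive at $0$. The arc $\Gamma_p$ does not meet $(-\infty,0]$. So on $[0,\infty)$ we have, with principal roots,
$$\Phi'=\sqrt{x^2+1}\,\sqrt R,\qquad\Psi'=\sqrt{x^2+1}\,\sqrt{R+1}.$$
Let $w\in\Gamma_p$. By \eqref{algebra}, $(A\sqrt w)^2=w+\tau$ with $\tau>0$ and $w/\tau\in\mathcal E$. Each ray from $0$ meets $\mathcal E$ only once, so $\tau=1$. Since $\re A\sqrt w>0$, we get $A\sqrt w=\sqrt{w+1}$. Thus
\begin{equation}\label{match}
\Psi=A\circ\Phi\qquad\text{on }[0,\infty).
\end{equation}

As $z\to\infty$ in $\overline\Omega$, we have $\Phi(z)=(\frac12\sqrt v+o(1))z^2$. On $[0,\infty)$, the function $\re\Phi$ increases strictly. The segment $[0,iy_0]$ is mapped bijectively onto $[0,iI_0]$, and the ray $[iy_0,i\infty)$ onto $iI_0+(-\infty,0]$. So $\Phi$ is injective on $\partial\Omega$. By the asymptotics, $\Phi$ omits the points $-iT$ for large $T>0$. The argument principle, applied to $1/(\Phi+iT)$, shows that $\Phi$ maps $\Omega$ conformally onto the component of $\CC\setminus\Phi(\partial\Omega)$ which does not contain these points. The same holds for $\Psi$, with $I_1$ in place of $I_0$.

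By \eqref{match} and the choice of $p$, we have $\Psi(\partial\Omega)=A\Phi(\partial\Omega)$. As $A$ preserves the negative imaginary axis, also $\Psi(\Omega)=A\Phi(\Omega)$. Hence $f=\Psi^{-1}\circ A\circ\Phi$ is a homeomorphism of $\overline\Omega$ which is $K$-quasiconformal in $\Omega$, fixes $[0,\infty)$ pointwise and preserves the imaginary axis. Extend it to $\HH$ by $f(-\bar z)=-\overline{f(z)}$. Since $\varphi(-\bar z)=\overline{\varphi(z)}$, the extension has Beltrami coefficient $k\overline\varphi/|\varphi|$ in all of $\HH$. Its second differential agrees with $\psi$ in $\Omega$, and so everywhere. This is the required triple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symm}]
Composing $f$ with a M\"obius map of the target does not change $\varphi$ and keeps $h$ symmetric. So we may assume that $f(0)=0$. Lift the triple by the covering $z\mapsto e^{2\pi iz}$ of $\D\setminus\{0\}$. The lift is a periodic triple on $\HH$ whose first differential is
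$$\varphi_1(z)=-4\pi^2e^{4\pi iz}\varphi(e^{2\pi iz}).$$
This function is integrable over a period strip.

Let $H$ be the lifted boundary map, and let $y_n\to0$. By compactness of $\mathcal F$, the maps $H^{z_n}$ subconverge. By symmetry, every limit preserves midpoints. As it also fixes $0$ and $1$, it is the identity. Thus $\omega\to0$ uniformly as $y\to0$. Proposition \ref{periodic} now shows that $y^{2-2\beta}|\varphi_1|\le Cy^{-2\beta}N^2$ is bounded in $0<y<1$, for every $\beta\in(0,1)$. This is the assertion.
\end{proof}

\begin{remarkb}
The map $f$ need not be $C^1$ at a boundary zero of $\varphi$. For example, $\Phi(z)=z^2$ and $\Psi(w)=K^{1/2}w^2$ define a triple on $\HH$ with $h=\id$, whose map is homogeneous of degree one and is not linear. Theorem \ref{sharp} describes zeros of $\varphi$ which approach such a point, and it rules out every local estimate beyond $C^{1,1}$. It does not provide a single $C^\infty$ diffeomorphism of $\T$ whose differential lies in no class $C^{2,\alpha}(\overline\D)$. We do not know whether such a diffeomorphism exists.
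\end{remarkb}

\end{document}
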